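# Oscillating wandering domains of entire functions of minimal growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the least possible growth, including the constant, of an entire function with an oscillating wandering domain of each of the six possible types. At this minimal growth, every sequence of finite Blaschke products can be realised exactly as the internal dynamics, on domains with $C^\infty$ boundaries. We also show that analytic boundaries occur only in the eventually isometric case, and that functions of sufficiently slow growth have no unbounded orbit of simply connected Fatou components.

## 1. Introduction

Let $f$ be a transcendental entire function, $U$ a wandering domain, and $U_m$ the Fatou component containing $f^m(U)$. The domain $U$ is *oscillating* if its orbits are unbounded but do not tend to $\infty$.

Benini, Evdoridou, Fagella, Rippon and Stallard [BEFRS] classified simply connected wandering domains in two ways.

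- Hyperbolic distances between typical pairs of orbits tend to zero, decrease to a positive limit without reaching it, or are eventually constant. Accordingly, $U$ is *contracting*, *semi-contracting* or *eventually isometric*.
- In an oscillating domain, either $\operatorname{dist}(f^m(z),\partial U_m)\to0$ for all $z\in U$ (*orbits converge to the boundary*), or this holds for no $z\in U$ (the *bungee* case).

This gives six types of oscillating wandering domains.

### Previous results

Eremenko and Lyubich [EL] constructed the first oscillating wandering domain. Evdoridou, Rippon and Stallard [ERS] realised all six types by bounded, asymptotically round domains. They did so by approximating an arbitrary sequence of finite Blaschke products, interspersed with affine maps.

Evdoridou, Martí-Pete and Rempe [EMR] replaced approximation by exact conjugacy, for much more general models. They obtained all six types with $C^\infty$ Jordan boundaries, and with $U=\mathbb D$ in the eventually isometric case. None of these constructions bounds the growth of $f$.

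The smallest growth for which I know of an earlier oscillating example is order $1/2$, due to Martí-Pete and Shishikura [MS]. Without the requirement of oscillation, Glücksam and Pardo-Simón [GP] realised every analytic Jordan domain, with univalent iterates, in every order in $(0,1)$. There are also escaping simply connected wandering domains of order zero [Si].

### New results

Write $M(r,f)=\max_{|z|=r}|f(z)|$, let $\log_2$ denote the logarithm to base 2, and put
$$\tau(f)=\limsup_{r\to\infty}\frac{\log M(r,f)}{\log r\cdot\log_2(\log r)}.$$
Finiteness of $\tau(f)$ is much stronger than having order zero.

**Theorem 1 (realisation).** Let $(b_j)_{j\ge1}$ be non-constant finite Blaschke products, and let $\kappa\in\{1,2\}$. There is a transcendental entire function $f$ with $\tau(f)=\kappa$ and an oscillating wandering domain $U$ with the following properties.

1. Each $U_m$ is a bounded Jordan domain with $C^\infty$ boundary. It lies between two concentric discs whose ratio of radii tends to 1 as $m\to\infty$.
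2. There are Riemann maps $\phi_m:\mathbb D\to U_m$ and times $m_1<m_2<\cdots$ such that $\phi_{m+1}^{-1}\circ f\circ\phi_m$ equals $b_j$ for $m=m_j$, and is the identity for all other $m$.
3. If $\kappa=1$, orbits converge to the boundary. If $\kappa=2$, then $U$ is of bungee type.

**Theorem 2 (optimality).** If $f$ has an oscillating wandering domain, then $\tau(f)\ge1$. If it has one of bungee type, then $\tau(f)\ge2$.

**Corollary.** For each of the six types, the minimum of $\tau(f)$ over functions with an oscillating wandering domain of that type is attained. It is 1 for the three types converging to the boundary, and 2 for the three bungee types.

*Proof.* The choices $b_j(z)=z^2$ and $b_j(z)=z$ give contracting and eventually isometric domains. As in [ERS], take also $b_j(z)=z(z+\lambda_j)/(1+\lambda_jz)$, with $0<\lambda_j<1$ and $\prod\lambda_j>0$. These maps strictly decrease hyperbolic distances, fix 0, and satisfy $b_j(x)\ge\lambda_jx$ on $(0,1)$. So they give a semi-contracting domain. ∎

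The method behind Theorem 2 also applies to escaping domains.

**Theorem 3.** Suppose that a point of the Fatou set of a transcendental entire function $f$ has an unbounded orbit that meets only simply connected Fatou components. Then
$$\liminf_{r\to\infty}\frac{\log M(r,f)}{\log r\cdot\log_2(\log\log r)}\ge1.$$

The survey [BR, §6.5] asks whether there are functions of arbitrarily slow growth whose Fatou components are all simply connected, at least one of them escaping. Theorem 3 shows that there are not. I make no claim that Theorem 3 is sharp.

Finally, "$C^\infty$" in Theorem 1 and in [EMR] cannot be replaced by "analytic" for any contracting or semi-contracting type.

**Theorem 4.** If a wandering domain $U$ of a transcendental entire function is the interior of an analytic Jordan curve, then $f:U_m\to U_{m+1}$ is conformal for all large $m$.

### The idea

To return from $|z|=e^x$, a domain must have relative size about $e^{-x}$ or less, up to logarithmic factors in the exponent. Passing near a simple critical point squares its size, and each critical point can be exploited only once. So about $\log_2x$ critical points are needed. Our construction exploits almost every critical point.

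Several ingredients have precedents. Chains of critical points of infinite products are used in [Be2], and zeros are placed at critical values in [BC]. Parameters are selected by fixed point arguments in [FJL, MS]. Obtaining exact conjugacy by interpolation along critical orbits is the method of [EMR]. We prove the versions we need.

## 2. Standard facts

We use basic Fatou–Julia theory [Be1]. We also use Baker's theorem [Ba, Theorem 3.1]: in a multiply connected Fatou component the iterates tend to $\infty$, and all sufficiently late images are multiply connected. In particular, oscillating wandering domains are simply connected.

Let $V\subsetneq\mathbb C$ be simply connected. The Schwarz lemma and Koebe's theorems give the following.

**(K1)** Let $g:D(a,\delta)\to V$ be holomorphic and $\delta'=\operatorname{dist}(g(a),\partial V)$. Then $|g'(a)|\le4\delta'/\delta$. On $|z-a|\le\delta/2$ we have $|g-g(a)|\le8\delta'$ and $|g'|\le48\delta'/\delta$.

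**(K2)** If $z,w\in V$ are at hyperbolic distance at most $R$, then $|z-w|$ and $\operatorname{dist}(w,\partial V)$ are at most $C(R)\operatorname{dist}(z,\partial V)$.

We also need an elementary estimate for products.

**(J)** Let $g(z)=cz^p\prod(1-z/w_i)$ have $n_g(x)=O(\log x)$ zeros in $|z|\le e^x$. Then $\sum_i e^{-|x-\log|w_i||}=O(\log x)$. Consequently, by Jensen's formula,
$$\log M(e^x,g)=\int_0^xn_g(t)\,dt+O(\log x).$$

## 3. Lower bounds

Let $z_j=f^j(z_0)$ be an unbounded orbit in simply connected Fatou components. Put
$$x_j=\log|z_j|,\qquad \delta_j=\operatorname{dist}(z_j,J(f)),\qquad s_j=\log(|z_j|/\delta_j).$$
Then $\delta_j\le|z_j|+O(1)$. Let $m(x)=\log M(e^x,f)$, so that $m(x)/x\to\infty$. Let $n(x)$ count the zeros of $f$ in $|z|\le e^x$. Constants in this section may depend on $f$ and $z_0$.

**Lemma 5.** Let $X$ be large, with $m(X)\le X\log^2X$. Let $t\ge X^{1/4}$ and $t+3\le t'\le X/4$. Suppose that $f$ has no zeros with $t-\sqrt t<\log|z|<t'+\sqrt t$, and put $k=n(t)$. Then some $j$ satisfies $x_j>t$ and
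$$\tfrac12\log(t'/t)-\log k-3\le s_j\le C\,2^k.$$

*Proof.* **Approximation by a monomial.** Jensen's formula gives $n(X/2)\le3\log^2X$. Write $f=Pg$, where $P=cz^p\prod(1-z/w_i)$ contains the zeros in $|z|\le e^{X/2}$ and $g(0)=1$. On $|z|=e^X$ we have $|P|\ge|c|$, so $\log|g|\le m(X)+O(1)$. The Borel–Carathéodory inequality gives $g=1+o(1)$ on $|z|\le e^{X/4+1}$. Hence, using Cauchy's estimate for the derivative,
$$f(z)=c'z^k(1+o(1)),\qquad zf'(z)/f(z)=k+o(1)\qquad(t\le\log|z|\le t'). \tag{1}$$
Here $|c'|=|c|\prod_{|w_i|\le e^t}|w_i|^{-1}$. Since $m(t)/t\to\infty$, the integer $k$ is large and $|c'|$ is small. Thus $2x_i\le x_{i+1}\le kx_i$ whenever $x_i\in[t,t']$.

**Choice of $j$.** Let $i$ be the first index with $x_i>t$. If $x_i>t+2$, put $(j,u)=(i,t)$. Otherwise put $(j,u)=(i+1,t+2)$. In both cases $x_0,\dots,x_{j-1}\le u$ and
$$u+2<x_j\le m(u)\le2kt.$$
Put $\rho=e^{u+1}$ and $R=\min_{|z|=\rho}|f|$. By (1), $2\rho<|z_j|<R/2$.

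**Upper bound.** Let $B=D(z_j,|z_j|/2)$, so $B\subset\{\rho<|z|<R\}$. For $i<j$, let $B_i$ be the component of $f^{-(j-i)}(B)$ containing $z_i$. By downward induction,
$$B_i\subset W:=\{z:|z|<\rho,\ |f(z)|<R\}.$$
The $B_i$ are simply connected by the maximum principle. They are pairwise disjoint, since an intersection could be iterated forward to a point of $B\cap W$.

The map $f:W\to D(0,R)$ is proper of degree $k$, so it has fewer than $k$ critical points. If $B_i$ contains $q_i$ of them, then $f^j:B_0\to B$ has degree
$$\Delta=\prod(1+q_i)\le2^k.$$

Fix a periodic cycle of $f$. For large $X$ it lies in $D(0,\rho)$, so $B_0$ omits it. Let $\phi:\mathbb D\to B_0$ be conformal with $\phi(0)=z_0$. By Koebe's theorems there is $\varepsilon>0$, independent of $X$, with $|\phi(\zeta)-z_0|\le\delta_0/2$ for $|\zeta|\le\varepsilon$.

Now $b=2(f^j\circ\phi-z_j)/|z_j|$ is a Blaschke product of degree $\Delta$. Jensen's formula and (K1) give
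$$\varepsilon^\Delta\le\max_{|\zeta|=\varepsilon}|b|\le16\delta_j/|z_j|.$$
Hence $s_j\le C2^k$.

**Lower bound.** Let $q\ge0$ be minimal with $x_{j+q}>t'$. Then $k^q\ge t'/(2kt)$. By (1) and (K1),
$$k^{q/2}\,|z_{j+q}|/|z_j|\le|(f^q)'(z_j)|\le8|z_{j+q}|/\delta_j.$$
This gives the lower bound for $s_j$. ∎

### Proof of Theorem 3

Suppose that $m(X)\le AX\log_2\log X$ for arbitrarily large $X$, where $A<A'<1$. Jensen's formula gives $d:=n(\sqrt X)\le A'\log_2\log X$.

Some interval $(\alpha,\beta)\subset[X^{1/4},X^{1/2}]$ with $\log(\beta/\alpha)\ge(\log X)/(4d+4)$ contains no number $\log|w|$ with $f(w)=0$. Lemma 5, with $t=2\alpha$ and $t'=\beta/2$, gives
$$c\,\frac{\log X}{\log\log X}\le C2^d\le C(\log X)^{A'}$$
for some $c>0$. This is false for large $X$. ∎

### Proof of Theorem 2

Let $z_0$ lie in an oscillating wandering domain. We may assume that $\tau=\tau(f)<\infty$. Then $f$ and $f'$ have order zero, and (J) applies to both.

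Let $\nu(x)=O(\log x)$ count the critical points in $|z|\le e^x$, and put $I(x)=\int_0^x\nu$. For large $x$, Cauchy's estimate, integration of $f'$ and (J) give
$$I(x-1)\le m(x)\le x+I(x)+O(\log x). \tag{2}$$
In particular, $m(x)\ge x\nu(x/2)/3$.

**Step 1: one iterate.** Suppose that $x_j$ is large. Put $N_j=\nu(x_j+1)-\nu(x_j-1)$ and $s_j^+=\max(s_j,0)$.

Average $\log|f'|$ over the circle about $z_j$ of radius $r=\min(\delta_j,|z_j|)/2$. A factor $1-z/c$ of $f'$ contributes $\log(\max(|z_j-c|,r)/|c|)$. For the critical points counted by $N_j$, this is at least $\log^+|z_j/c|-s_j^+-O(1)$. For the others it is at least $\log^+|z_j/c|-O(e^{-|x_j-\log|c||})$.

The average is therefore at least $I(x_j)-N_js_j^+-O(\log x_j)$. By (K1) it is at most $\log(48\delta_{j+1}/\delta_j)$. With (2), we obtain
$$\log\delta_{j+1}\ge m(x_j)-(N_j+1)s_j^+-O(\log x_j). \tag{3}$$

**Step 2: a domain that is too large escapes.** Define
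$$\omega_j=\nu(x_j/2),\qquad S_j=s_j^++\sqrt{x_j},\qquad \Theta_j=\frac{S_j(\log x_j)^{10}}{x_j\,\omega_j^8}.$$
Suppose that $x_j$ is large and $\Theta_j\le1$. Then $S_j=O(x_j/\log^2x_j)$, so $(N_j+1)S_j=o(x_j)$. From (3) and $x_{j+1}\le m(x_j)$ we get
$$x_{j+1}\ge\omega_jx_j/4,\qquad s_{j+1}^+\le(N_j+1)S_j.$$

Since $f'$ has infinitely many zeros, $\omega_j$ is large. Hence $N_j\le\omega_{j+1}-\omega_j$. Writing $u=\omega_{j+1}/\omega_j\ge1$, we find
$$\frac{S_{j+1}/x_{j+1}}{S_j/x_j}\le\frac{4(N_j+1)}{\omega_j}+\frac2{\sqrt{\omega_j}}\le\frac12+4(u-1)\le\frac{u^8}2.$$
Also $(\log x_{j+1}/\log x_j)^{10}\le2$. So $\Theta_{j+1}\le1$ and $x_{j+1}\ge2x_j$. By induction the orbit escapes, a contradiction. Therefore
$$s_j\ge x_j/(\log x_j)^{11}\quad\text{whenever }x_j\text{ is large}. \tag{4}$$

**Step 3: the bound $\tau\ge1$.** Let $x$ be large. Since $n(x)=O(\log x)$, we can apply Lemma 5 with $X=4x$ and some $t$ and $t'=t+3$ in $[x/2,x]$. It gives $j$ with $x_j>x/2$ and $s_j\le C2^{n(x)}$. By (4), $n(x)\ge(1-o(1))\log_2x$. Jensen's formula now yields
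$$m(x)\ge(1-o(1))\,x\log_2x. \tag{5}$$

**Step 4: the bungee case.** By (2) and (5), $\nu(x)\ge I(x)/x\ge(1-o(1))\log_2x$. For every fixed $R>1$ we also have $(R-1)x\nu(x)\le m(Rx+1)$, so $\nu(x)\le(\tau+o(1))\log_2x$. Consequently
$$N_j\le(\tau-1+o(1))\log_2x_j.$$

In the bungee case there is $c>0$ with $\delta_j\ge c$ for infinitely many $j$. Along these indices $x_j\to\infty$, because the $U_j$ are disjoint. If $\tau<2$, $\delta_j\ge c$ and $x_j$ is large, then (3) gives
$$\log\delta_{j+1}\ge(2-\tau-o(1))\,x_j\log_2x_j>3x_j.$$
So $\delta_{j+1}\ge c$ and $x_{j+1}>2x_j$. Again the orbit escapes, a contradiction. ∎

## 4. Proof of Theorem 1

Conjugating the sequence $(b_j)$ by a sequence of disc automorphisms, we may assume that $b_j(0)=0$ for all $j$. The notation of this section is independent of Section 3.

Fix a large integer $d$. The construction has stages $p=1,2,\dots$, each with a parameter $n\ge d$. Implied constants are absolute unless marked otherwise. Inequalities valid for large $n$ hold at every stage once $d$ is large enough.

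### 4.1 Sites and scales

We first choose *sites* $a_k\in\mathbb C$, with $x_k=\log|a_k|$ increasing, and multiplicities $N_k$. The function $f$ will be a perturbation of $z^d\prod(1-z/a_k)^{N_k}$. Put $n_0=d$ and
$$n_k=d+N_1+\dots+N_k,\qquad \varepsilon_k=e^{-n_k},\qquad G_k=a_k^d\prod_{i<k}(-a_k/a_i)^{N_i},$$
$$T_k=\log|G_k|=dx_k+\sum_{i<k}N_i(x_k-x_i).$$
A site is *simple* if $N_k=1$, and a *cluster* otherwise. For a simple site put
$$\Lambda_k=-\frac{G_k}{a_k},\qquad v_k=\frac{G_k}{n_k}\Big(1-\frac1{n_k}\Big)^{n_k-1},\qquad \mu_k=-\frac{n_kG_k}{a_k^2}\Big(1-\frac1{n_k}\Big)^{n_k-2}.$$
These will approximate $f'(a_k)$, and the values of $f$ and $f''$ at the critical point near $a_k$.

Some sites will be called *stations*. Each station has a *scale* $\sigma_k\ne0$ and a *word*, which is a finite list of simple sites. The wandering domain will visit the stations in order, with radius about $|\sigma_k|$. Between one station and the next it will visit the sites in the word. Write $s_k=\log(1/|\sigma_k|)$.

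A stage starts with three data: the current value $n$ of $n_k$, an upper bound $X$ for all previous $x_k$, and the scale $e^{-s}$ of its first station. They will satisfy
$$n^{20}\le X\le2^n,\qquad n^4X\le s\le n^6X. \tag{6}$$
Initially $n=d$, $X=2^d$ and $s=d^5X$. Set
$$\ell=\lceil\log_2(n\log^2n)\rceil,\quad L=n\ell,\quad \hat n=n+L+\ell,\quad N=\lceil n^{3/4}\rceil,\quad K=e^{n^{1/4}}.$$
Thus $\hat n\sim n\log_2n$ and $\hat n\le2^\ell$.

**The run.** Add $L+\ell$ simple sites, temporarily numbered from 1:
$$a_i=e^{(2+i/\ell)X}\quad(1\le i\le\ell),\qquad a_{i+\ell}=v_i\quad(1\le i\le L).$$
We have $x_{i+\ell}=T_i-\log n_i+O(1)$. Inductively, $T_i\ge n(x_i-X)$ and $T_{i+1}-T_i\ge n(x_{i+1}-x_i)$, and hence
$$x_{i+1}-x_i\ge X/\ell,\qquad nx_i/3\le x_{i+\ell}\le T_i\le\hat nx_i. \tag{7}$$
Put $Y=x_{L+\ell}$. Then $(n/3)^nX\le Y\le3\hat n^nX$. Since $X\le2^n$ and $2^L\ge(n\log^2n)^n$,
$$2^L\ge2^nY. \tag{8}$$

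The first $L$ sites are *run stations*. Station $i$ has the one-letter word $(i+\ell)$. Put
$$\sigma_1=e^{-s},\qquad \sigma_{i+1}=K\mu_i\Lambda_{i+\ell}\sigma_i^2\quad(1\le i\le L).$$
By (7),
$$0\le2s_i-s_{i+1}\le3T_{i+\ell}\le5\hat n^2\,2^iX.$$
Divide by $2^i$ and sum, using $5\hat n^2LX\le s/2$. This gives
$$2^{i-2}s\le s_i\le2^{i-1}s\quad(i\le L+1),\qquad T_{i+\ell}\le s_i/n\quad(i\le L). \tag{9}$$

**Clusters.** Every cluster $k$ is a station. Its *exit scale* is
$$e^{-\tilde s_k}=e^{x_k/2}|G_k|\,|\sigma_k/a_k|^{N_k},\quad\text{that is,}\quad \tilde s_k=N_k(s_k+x_k)-T_k-x_k/2. \tag{10}$$
The scale of the following station is defined to be $e^{-\tilde s_k}\prod|\Lambda_j|$, where $j$ runs through the word of $k$.

After the run, add the *main cluster* at $e^{2Y}$, with multiplicity $N$ and scale $\sigma_{L+1}$. By (6), (8) and (9), it has $2^L\le\tilde s\le n^72^{L+n}$. Its word consists of $\nu$ copies of site $L-\ell$ of the run, followed by all simple sites constructed so far, from all stages, in increasing order.

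For $\nu=0$, the next station has $s$-value at least $2^L-\hat n^2Y>n^6Y$. Increasing $\nu$ by one lowers this value by $\log|\Lambda_{L-\ell}|$, and
$$2\le\log|\Lambda_{L-\ell}|\le x_L\le3Y/n.$$
So either of the following choices can be made, with $\nu\le n^72^{L+n}$.

- **If $\kappa=1$,** choose $\nu$ so that the next $s$-value lies in $[n^5Y,n^6Y]$. The stage ends.
- **If $\kappa=2$,** choose $\nu$ so that it lies in $[-3Y/n,0]$. Add seven clusters at $e^{3Y},e^{4Y},\dots,e^{9Y}$, with empty words. The first, called the *large cluster*, has multiplicity $\hat n+2N$. The other six have multiplicity $N$. The stage ends.

The large cluster has scale at least 1. It has $T_k\le3Y(\hat n+N)$, so (10) gives $2NY\le\tilde s_k\le4\hat nY$. The other six have $T_k+x_k/2\le30\hat nY=o(N^2Y)$, so $Ns_k/2\le\tilde s_k\le2Ns_k$. Thus the final $s$-value lies in $[n^5Y,n^6Y]$ for $\kappa=2$ as well.

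We mark the parameters of the next stage by primes. We have $n'=(\kappa+o(1))\hat n$, and we take $X'=9Y$. Then (6) holds again.

Return now to the global numbering of sites. The construction gives
$$x_k-x_{k-1}\ge3n_k,\qquad x_k\ge n_k^{10},\qquad |\sigma_k/a_k|\le e^{-0.9x_k}\ \text{ at stations}. \tag{11}$$
It also gives
$$n_k\le(\kappa+o(1))\log_2x_k\qquad(k\to\infty). \tag{12}$$
Indeed, $\log_2Y\ge n\log_2(n/3)\sim\hat n$. This proves (12) for clusters, and shows that $n\le(\kappa+o(1))\log_2X$ at the start of a stage. The $i$th site of a run has $n_k=n+i$, and (7) gives $\log_2x_k\ge\log_2X+(1-o(1))i-O(\log n)$. This proves (12) for simple sites.

Nothing chosen so far depends on $(b_j)$.

### 4.2 A compact family of functions

Let $\mathcal P_k$ be the set of monic polynomials $P_k$ of degree $N_k$ with
$$|P_k(u)-u^{N_k}|\le\varepsilon_k^{N_k}\quad\text{for }|u|=\varepsilon_k.$$
By the Schwarz lemma at infinity, $|P_k(u)/u^{N_k}-1|\le\varepsilon_k/|u|$ for $|u|\ge\varepsilon_k$. At a simple site, $P_k(u)=u+e_k$ with $|e_k|\le\varepsilon_k$.

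The product $\mathcal P=\prod\mathcal P_k$ is compact and convex. For $P\in\mathcal P$ define
$$f(z)=z^d\prod_kP_k(1-z/a_k).$$
This is a transcendental entire function, depending continuously on $P$. It has $N_k$ zeros within $\varepsilon_k|a_k|$ of $a_k$, and no others except at 0. By (12) and (J),
$$\tau(f)\le\kappa. \tag{13}$$

For $|u|\le1/2$ we have
$$f(a_k(1-u))=\Phi_k(u)P_k(u),\qquad \Phi_k(u)=G_k(1-u)^{n_{k-1}}(1+O(\varepsilon_k)). \tag{14}$$
Indeed, by (11), the factors with $i<k$ contribute a total relative error $O(n_ke^{-3n_k})$, and each factor with $i>k$ is $1+O(\varepsilon_i)$.

**Lemma 6.** Let $k$ be a simple site.

(a) On $D_k=D(a_k,4\varepsilon_k|a_k|)$ we have $f'=\Lambda_k(1+O(n_k\varepsilon_k))$. There is a branch of $f^{-1}$,
$$\psi_k:D(0,\varepsilon_k|G_k|)\to D(a_k,3\varepsilon_k|a_k|).$$
Its domain contains $D(0,5|a_{k^+}|)$, where $k^+$ is the next simple site.

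(b) There is a critical point $c_k=a_k(1-1/n_k+O(\varepsilon_k))$ such that, for $|z-c_k|\le1$,
$$f''(z)=\mu_k(1+O(n_k\varepsilon_k)),\qquad f(z)=v_k(1+n_ke_k+O(\varepsilon_k)).$$

Both $\psi_k$ and $c_k$ depend continuously on $P$.

*Proof.* (a) For $|u|\le8\varepsilon_k$, (14) reads $f/G_k=(u+e_k)(1+O(n_k\varepsilon_k))$. Cauchy's estimate and Rouché's theorem give the estimate for $f'$ and the branch $\psi_k$.

If $a_{k^+}=v_i$ for some $i$, then $i\le k-1$, so $x_{k^+}\le T_{k-1}\le T_k-3n_k$. Otherwise $x_{k^+}\le27x_k$, while $T_k\ge dx_k$. In both cases $T_k-n_k\ge x_{k^+}+2$, as required.

(b) Let $\varphi(u)=u(1-u)^{n_k-1}$, so $\varphi'(u)=(1-u)^{n_k-2}(1-n_ku)$. On $|u|\le2/n_k$ we have $f/G_k=\varphi+O(\varepsilon_k)$. On $|u-1/n_k|\le1/(2n_k)$, the first and second $u$-derivatives of the error are therefore $O(n_k\varepsilon_k)$ and $O(n_k^2\varepsilon_k)$.

Rouché's theorem gives a unique critical point in this disc, at $u=1/n_k+O(\varepsilon_k)$. The estimate for $f''$ follows because $|\varphi''(1/n_k)|\asymp n_k$ and $\varphi'''=O(n_k^2)$. Finally, for $u=1/n_k+O(\varepsilon_k)$,
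$$f=G_k\varphi(u)(1+e_k/u)(1+O(\varepsilon_k))=v_k(1+n_ke_k+O(\varepsilon_k)).$$
Continuity in $P$ follows from uniqueness and Hurwitz's theorem. ∎

Give each station a centre and a chart:
$$z_k=\begin{cases}c_k+K\sigma_k&\text{at a run station},\\ a_k&\text{at a cluster},\end{cases}\qquad A_k(\zeta)=z_k+\sigma_k\zeta.$$
Let $k'$ denote the station after $k$. If the word of $k$ is $(j_1,\dots,j_q)$, put
$$\Psi_k=\psi_{j_1}\circ\dots\circ\psi_{j_q},\qquad y_k=\Psi_k(z_{k'}).$$
The empty word gives the identity. By Lemma 6(a), $\Psi_k$ is defined and univalent on $D(0,5|a_{k'}|)$.

### 4.3 Selecting the function

We define a continuous self-map $P\mapsto P^*$ of $\mathcal P$ whose fixed points have the required dynamics. At simple sites that are not stations, put $e_k^*=0$.

**Run stations.** Put
$$e_k^*=e_k-\frac{f(z_k)-y_k}{n_kv_k}.$$
Since $a_{k+\ell}=v_k$, we have $y_k=v_k(1+O(\varepsilon_k))$. Lemma 6(b) gives $e_k^*=O(\varepsilon_k/n_k)$, so $|e_k^*|\le\varepsilon_k$.

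Define the transition map
$$\Gamma_k(\zeta)=A_{k'}^{-1}\Big(f\big(y_k+f(A_k(\zeta))-f(z_k)\big)\Big).$$
Let $|\zeta|\le e^{s_k/3}$. Integrating $f'(c_k+w)=\mu_kw(1+O(n_k\varepsilon_k))$ gives
$$f(A_k(\zeta))-f(z_k)=K\mu_k\sigma_k^2\Big[\zeta+\frac{\zeta^2}{2K}+O(n_k\varepsilon_k)\Big(|\zeta|+\frac{|\zeta|^2}K\Big)\Big].$$
By (9) this has modulus less than 1, so Lemma 6(a) applies in $D_{k+\ell}$. The definition of $\sigma_{k'}$ then yields
$$\Big|\Gamma_k(\zeta)-\zeta-\frac{\zeta^2}{2K}\Big|\le e^{-n/2}\Big(|\zeta|+\frac{|\zeta|^2}K\Big)\qquad(|\zeta|\le e^{s_k/3}). \tag{15}$$

**Clusters.** Put $\beta_k=\sigma_{k'}\Psi_k'(z_{k'})$. The sum of $n_j\varepsilon_j$ over the word of $k$ is $O(1)$. Indeed, $\sum_jn_je^{-n_j}=O(1)$, and the repeated letter contributes at most $n^72^{L+n}\,\hat n\,e^{-(n+L-\ell)}=o(1)$. So Lemma 6(a) and (10) give
$$|\beta_k|\asymp e^{x_k/2}|G_k|\,|\gamma|^{N_k},\qquad\text{where }\gamma=-\sigma_k/a_k. \tag{16}$$

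**Lemma 7.** Let $k$ be a cluster. Let $W$ be a monic polynomial of degree $N_k$ with all zeros in $\mathbb D$. Let $q$ be a polynomial of degree less than $N_k$, with $|q|\le2$ on $\mathbb D$. There is $P_k^*\in\mathcal P_k$, continuous in $(P,q)$, such that
$$Q(\zeta)=\frac{\Phi_k(\gamma\zeta)P_k^*(\gamma\zeta)-y_k}{\beta_k}$$
has the following properties: $W$ divides $Q-q$, and $|Q-q|\le e^{-x_k/3}$ on $|\zeta|\le2n$.

*Proof.* Put
$$h(u)=\frac{y_k+\beta_kq(u/\gamma)}{\Phi_k(u)},\qquad \widetilde W(u)=\gamma^{N_k}W(u/\gamma).$$
We have $|y_k|\le2e^{27Y}$ and $T_k\ge dx_k\ge2dY$. On $|u|\le2\varepsilon_k$, the maximum principle gives $|q(u/\gamma)|\le2(2\varepsilon_k/|\gamma|)^{N_k-1}$. Hence, on that disc, (11) and (16) give
$$|h|\le Ce^{-x_k}+Ce^{x_k/2}|\gamma|\le e^{-x_k/3}=o(\varepsilon_k^{N_k}).$$
Also $\widetilde W(u)=u^{N_k}(1+o(1))$ for $|u|\ge\varepsilon_k$.

The Hermite interpolation polynomial of $h$ at the zeros of $\widetilde W$ is $h-\widetilde Wh_1$, where
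$$h_1(u)=\frac1{2\pi i}\int_{|w|=2\varepsilon_k}\frac{h(w)\,dw}{\widetilde W(w)(w-u)}=o(1)\qquad(|u|\le\varepsilon_k).$$
So $P_k^*=h+\widetilde W(1-h_1)$ is a monic polynomial of degree $N_k$, and it belongs to $\mathcal P_k$. Finally,
$$Q(\zeta)-q(\zeta)=\beta_k^{-1}\gamma^{N_k}\,\Phi_k(\gamma\zeta)\,(1-h_1(\gamma\zeta))\,W(\zeta).$$
By (16) this is $O(e^{-x_k/2}(2n+1)^{N_k})$ on $|\zeta|\le2n$, which suffices by (11). ∎

At each cluster that is not a main cluster, apply Lemma 7 with $q(\zeta)=\zeta$ and $W(\zeta)=\zeta^{N_k}$. Put $\Gamma_k=Q$.

**Passage between main clusters.** Let $k=k(p)$ be the main cluster of stage $p$. The map $(\Psi_k\circ A_{k'}-y_k)/\beta_k$ is univalent on $D(0,e^Y)$, fixes 0, and has derivative 1 there. By Koebe's theorems, its inverse $S_p$ satisfies $S_p(\xi)=\xi+O(e^{-Y}|\xi|^2)$ on $|\xi|\le n$.

Let $E_p$ be $S_p$ followed by the maps $\Gamma_j$ of all stations strictly between $k(p)$ and $k(p+1)$. These are at most seven clusters, and the $L'$ run stations of stage $p+1$. Since $K'\ge K^2$, summing the errors in (15) and Lemma 7 gives
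$$E_p(0)=0,\qquad |E_p(\xi)-\xi|\le1/K\qquad(|\xi|\le n). \tag{17}$$
The same holds for every initial part of this composition.

**Inserting the Blaschke products.** We choose stages $p_1<p_2<\cdots$, with $p_{j+1}\ge p_j+2$. Put $g_{p_j}=b_j$, and $g_p=\mathrm{id}$ at all other stages. For $i\le p$ let $B_{i,p}=g_{p-1}\circ\dots\circ g_i$, with $B_{p,p}=\mathrm{id}$. Define
$$w_p(\zeta)=\zeta\prod_c(\zeta-B_{1,p}(c))^2,$$
where $c$ runs through the critical points of $B_{1,p+1}$ in $\mathbb D$, with multiplicity. Each critical point of $B_{i,p+1}$ lifts under $B_{1,i}$ to such a point $c$ of at least the same multiplicity. Therefore
$$(B_{i,p+1}')^2\ \text{ divides }\ w_p\circ B_{i,p}\ \text{ in }\mathbb D\qquad(i\le p). \tag{18}$$

At stage $p$, the maps $g_p$, $B_{i,p}$, $B_{i,p+1}$ and $w_p$ belong to a finite set determined by the products $b_j$ inserted so far. This set does not depend on the stages at which they were inserted. We write $O_b$ for bounds depending only on this set. Such bounds include $\deg w_p$, and the reciprocal width of an annulus about $\partial\mathbb D$ in which these Blaschke products have no poles or critical points.

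Only finitely many such bounds are used below. We choose the $p_j$ so large that, at every stage, all these constants are at most $\log n$. Before stage $p_1$ they are absolute.

**Main clusters.** Put $r=n^{-1/4}$. Let $q^0$ be the sum of the Taylor polynomial of $g_p$ of degree $N-1$ and the monomial
$$\Big(\frac{\zeta}{1+2r}\Big)^{N-1}.$$
Since $Nr\sim\sqrt n$, we have $|q^0-g_p|\le1/K$ on $|\zeta|\le1+r$, and $|q^0|\ge2e^{\sqrt n/2}$ on $|\zeta|=1+3r$.

Let $q^1$ be the Hermite interpolation polynomial of $E_p^{-1}\circ g_p-q^0$ at the zeros of $w_p$. It depends continuously on $P$. By (17), it is $O_b(1/K)$ on $|\zeta|\le2$.

Apply Lemma 7 with $q=q^0+q^1$ and $W=\zeta^{N-\deg w_p}w_p$. Call the resulting function $Q_p$, and put $H_p=E_p\circ Q_p$. Then $Q_p(0)=0$, and
$$w_p\text{ divides }H_p-g_p,\qquad |Q_p-g_p|,\ |H_p-g_p|\le K^{-1/2}\ \text{ on }|\zeta|\le1+r, \tag{19}$$
$$|Q_p|\ge e^{\sqrt n/2}\ \text{ on }|\zeta|=1+3r. \tag{20}$$

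**The fixed point.** Every coordinate of $P^*$ has now been defined as a continuous function of $P$. By the Schauder–Tychonoff theorem there is $P\in\mathcal P$ with $P^*=P$. Fix the corresponding function $f$.

At run stations we now have $f(z_k)=y_k$, so $\Gamma_k=A_{k'}^{-1}\circ f^2\circ A_k$. At clusters, (14) gives $f\circ A_k=y_k+\beta_kQ$. Thus all the transition maps are iterates of $f$ written in affine coordinates. In particular, there are times $0=t_1<t_2<\cdots$ with
$$H_p=A_{k(p+1)}^{-1}\circ f^{\,t_{p+1}-t_p}\circ A_{k(p)}.$$

### 4.4 Exact conjugacy

**Lemma 8.** There are injective maps $\theta_p\in C^\infty(\overline{\mathbb D})$, holomorphic in $\mathbb D$, such that
$$H_p\circ\theta_p=\theta_{p+1}\circ g_p\quad\text{on }\overline{\mathbb D}.$$
Moreover, $|\theta_p-\mathrm{id}|$ and $|\theta_p'-1|$ are at most $1/10$, and tend to 0 uniformly as $p\to\infty$.

*Proof.* Let $K_p$ and $\rho_p$ be the values of $K$ and $n^{-1/2}$ at stage $p$. Then $\rho_{p+1}\le\rho_p/3$.

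Fix $i\le p$ and write $B=B_{i,p+1}$. By (18), (19) and the maximum principle,
$$u=\frac{H_p\circ B_{i,p}-B}{(B')^2}$$
is holomorphic and $O_b(K_p^{-1/2})$ on $|\zeta|\le1+3\rho_p$.

Write $B(\zeta+h)=B(\zeta)+B'(\zeta)h+h^2R(\zeta,h)$. By the contraction principle, the equation
$$\eta+\eta^2R(\zeta,B'(\zeta)\eta)=u(\zeta)$$
has a holomorphic solution $\eta=O_b(K_p^{-1/2})$ on this disc. The map $\chi_{i,p}=\mathrm{id}+B'\eta$ then satisfies
$$B_{i,p+1}\circ\chi_{i,p}=H_p\circ B_{i,p},\qquad |\chi_{i,p}-\mathrm{id}|\le K_p^{-1/3}.$$
By Rouché's theorem it has an inverse $\lambda_{i,p}$ on $D(0,1+2\rho_p)$, obeying the same bound. Cauchy's estimate gives $|\lambda_{i,p}'-1|\le K_p^{-1/4}$ on $D(0,1+\rho_p)$.

For $i<p$, the maps $g_i\circ\chi_{i,p}$ and $\chi_{i+1,p}\circ g_i$ become equal after applying $B_{i+1,p+1}$. On $\partial\mathbb D$ both are within $O_b(K_p^{-1/3})$ of $g_i$. Local injectivity of $B_{i+1,p+1}$ near the circle shows that they agree there, and hence identically. Thus, on $|\zeta|\le1+K_p^{-1/4}$,
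$$g_i\circ\lambda_{i,p}=\lambda_{i+1,p}\circ g_i\quad(i<p),\qquad H_p\circ\lambda_{p,p}=g_p.$$

Put $\theta_{i,p}=\lambda_{i,i}\circ\lambda_{i,i+1}\circ\dots\circ\lambda_{i,p}$ on $D(0,1+\rho_p)$. For $p>i$, these identities give $H_i\circ\theta_{i,p}=\theta_{i+1,p}\circ g_i$ on $\overline{\mathbb D}$. On $D(0,1+\rho_p)$ we have
$$|\theta_{i,p}'-1|\le2\sum_{j\ge i}K_j^{-1/4},\qquad |\theta_{i,p}-\theta_{i,p-1}|\le2K_p^{-1/3}.$$
The series $\sum_pK_p^{-1/3}\rho_p^{-a}$ converges for every $a$. By Cauchy's estimates, $\theta_{i,p}$ therefore converges in $C^\infty(\overline{\mathbb D})$ as $p\to\infty$. The limit $\theta_i$ satisfies the stated identity and bounds. It is injective because $|\theta_i'-1|\le1/10$. ∎

### 4.5 Identifying the Fatou components

Put $\Omega_p=A_{k(p)}(\theta_p(\mathbb D))$, so that $f^{t_p}(\Omega_1)=\Omega_p$. Every forward image of $\Omega_1$ lies in some $D(a_k,|a_k|/2)$, and hence omits $\mathbb D$. By Montel's theorem, $\Omega_1$ lies in a Fatou component $U$.

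The orbit of $z_{k(1)}\in\Omega_1$ passes through all later centres, so it is unbounded. It also visits the fixed disc $D_1$ at every stage. By the classification of periodic components, $U$ is an oscillating wandering domain. In particular, every $U_m$ is simply connected.

**Lemma 9.** $U_{t_p}=\Omega_p$ for every $p$.

*Proof.* Let $V_p=A_{k(p)}^{-1}(U_{t_p})$. Then $V_p\supset\theta_p(\mathbb D)\supset D(0,1/2)$.

If the lemma fails, some $V_i$ contains a point $\xi_i\in\theta_i(\partial\mathbb D)$. Its images $\xi_{p+1}=H_p(\xi_p)$ satisfy $|\xi_p|\to1$, and stay at bounded hyperbolic distance from 0 in $V_p$. By (K2), $\operatorname{dist}(\xi_p,\partial V_p)$ is bounded below. So, for large $p$, some point of the circle $|\zeta|=1+3r$ lies at bounded hyperbolic distance from 0 in $V_p$.

Take $p$ large with $g_{p+1}=\mathrm{id}$. By (20), the Schwarz–Pick lemma and (K2),
$$(U_{t_p+1}-y_{k(p)})/\beta_{k(p)}\supset D(0,c\,e^{\sqrt n/2}),$$
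with $c>0$ independent of $p$. The passage from this coordinate to the first run station of stage $p+1$ has derivative close to 1 at 0, by (17). Also $\log K'=o(\sqrt n)$. So (K1) shows that, in the chart of that station, the Fatou component contains $D(0,8K')$.

Let $k$ be a station in this run, and let $8K'\le R\le e^{s_k/3}$. By (15), $|\Gamma_k|\ge R^2/(4K')$ on $|\zeta|=R$. As $\Gamma_k(0)=0$, it follows that
$$\Gamma_k(D(0,R))\supset D(0,R^2/(4K')).$$
Apply this at the $i$th station with $R=4K'\,2^{2^{i-1}}$, which (9) permits. After $L'$ steps we obtain
$$V_{p+1}\supset D(0,2^{2^{L'}}).$$

Since $g_{p+1}=\mathrm{id}$, the passage from $k(p+1)$ to the first station of stage $p+2$ also has derivative close to 1 at 0. That station has scale at least $e^{-(n')^6Y'}$ and centre of modulus at most $2e^{27Y'}$. By (K1), the Fatou component there contains a disc about the centre of radius
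$$2^{2^{L'}-3}\,e^{-(n')^6Y'}.$$
By (8), this disc contains the fixed point 0 of $f$. That is impossible for a wandering domain. ∎

We can now finish the proof of Theorem 1. Since $U$ is bounded, $U_m=f^m(U)$ for all $m$. Put $\phi_{t_p}=A_{k(p)}\circ\theta_p$, and
$$\phi_m=f^{\,m-t_p-1}\circ\big(y_{k(p)}+\beta_{k(p)}\,E_p^{-1}\circ\theta_{p+1}\big)\qquad(t_p<m\le t_{p+1}).$$
The two definitions agree at $m=t_{p+1}$.

By (17), $E_p$ is univalent on $D(0,n/2)$. Hence so are all the intermediate maps $\xi\mapsto f^{m-t_p-1}(y_{k(p)}+\beta_{k(p)}\xi)$. By Lemma 8, each $\phi_m$ is therefore a Riemann map of $U_m$ that extends to a smooth embedding of $\overline{\mathbb D}$. Koebe's distortion theorem shows that $(\phi_m-\phi_m(0))/\phi_m'(0)\to\mathrm{id}$ uniformly. This proves part 1.

Lemma 8 also gives $f\circ\phi_{t_p}=\phi_{t_p+1}\circ g_p$. At all other times $f\circ\phi_m=\phi_{m+1}$. This proves part 2, with $m_j=t_{p_j}$.

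If $\kappa=1$, then (13) and Theorem 2 show that $\tau(f)=1$ and that $U$ is not of bungee type. So orbits converge to the boundary.

If $\kappa=2$, each large cluster $k$ has scale at least 1. By (17) and Lemma 8, the component there contains $D(z_k,1/2)$. So $U$ is of bungee type, and (13) and Theorem 2 give $\tau(f)=2$. ∎

## 5. Proof of Theorem 4

Since $U$ is bounded and simply connected, $f^m:U\to U_m$ is proper and $U_m$ is simply connected. Choose Riemann maps $\phi_m:\mathbb D\to U_m$. By hypothesis, $\phi_0$ extends univalently to $D(0,R)$ for some $R>1$.

The function $F_m=f^m\circ\phi_0$ is holomorphic on $D(0,R)$. On $\mathbb D$ it equals $\phi_m\circ B_m$, where $B_m$ is a finite Blaschke product of some degree $d_m$. The sequence $(d_m)$ is non-decreasing, and we must show that it is bounded. Suppose that $d_m\to\infty$.

**Step 1.** *If $|z|,|w|<\sqrt R$ and $B_m(z)=B_m(w)$, then $F_m(z)=F_m(w)$.*

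Take the normalisation of an irreducible component of the curve $B_m(z)=B_m(w)$ through the given point. On this compact Riemann surface, $z$ and $w$ are non-constant meromorphic functions, and $|z|<1$ exactly when $|w|<1$. Let $V$ be the component of
$$\{\log^+|z|+\log^+|w|<\log R\}$$
containing the given point.

If $|z|\ge1$ throughout $V$, then $\log|zw|$ is harmonic on $V$, equals $\log R$ on $\partial V$, and is smaller inside. This is impossible. So $V$ contains a non-empty open set on which $|z|,|w|<1$. There $F_m(z)=F_m(w)$, and the identity theorem extends this to $V$.

**Step 2.** Fix $1<\rho<\sqrt R$. Let $z^*$ be a point of $|z|=\rho$ at which $|F_m|$ is largest. By Step 1 and the maximum principle, $B_m$ omits the value $B_m(z^*)$ in $D(0,\rho)$. This value lies outside $\overline{\mathbb D}$. After changing $\phi_m$ by a disc automorphism, we may assume that it is $\infty$. Then all zeros $\alpha_i$ of $B_m$ satisfy $|\alpha_i|\le1/\rho$.

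The functions
$$h_m(z)=z\prod_i\Big(\frac{1-\alpha_i/z}{1-\overline{\alpha_i}z}\Big)^{1/d_m}$$
are holomorphic and locally uniformly bounded on $1/\rho<|z|<\rho$, and $h_m^{d_m}$ is a unimodular multiple of $B_m$. Each $h_m$ maps the unit circle to itself with degree one. On the circle,
$$\frac{zh_m'(z)}{h_m(z)}=\frac1{d_m}\sum_i\frac{1-|\alpha_i|^2}{|z-\alpha_i|^2}\ge\frac{\rho-1}{\rho+1}.$$
So a subsequence converges to a map $h$ that is univalent near the circle. Along it, $h_m^{-1}\to h^{-1}$ on a fixed annulus about the circle.

**Step 3.** Let $J'=\phi_0^{-1}(J(f))$. By Step 1 and complete invariance of $J(f)$, the set $h_m(J')$ is, near the circle, invariant under rotation by $2\pi/d_m$. Since $J'$ is closed, $h(J')$ is invariant there under all rotations.

Consequently every Fatou point outside $\overline U$ and sufficiently close to $\partial U$ lies on a Jordan curve in the Fatou set that surrounds $\partial U$. So it lies in a multiply connected component.

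By Montel's theorem, there are points arbitrarily close to $\partial U$ that some $f^j$, $j\ge1$, maps into $U$. They lie outside $\overline U$, because $U$ is wandering and $\partial U\subset J(f)$. Thus a multiply connected component is mapped into $U$. This contradicts Baker's theorem, since every $U_m$ is simply connected. ∎
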